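\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\P{\mathcal P}
\def\G{\mathcal G}
\def\e{\varepsilon}
\def\om{\omega}
\def\vphi{\varphi}
\def\pa{\partial}
\def\s{\sigma}
\def\sh{^\sharp}
\DeclareMathOperator{\spt}{spt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Radial symmetry of interaction energy minimizers]{Radial symmetry of interaction energy minimizers via the Cauchy formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a radial kernel on $\R^n$, $n\ge2$, blows up at the origin and is strictly subharmonic elsewhere, then its interaction energy has at most one minimizer up to translations, and this minimizer is radial. This settles the symmetry and uniqueness problem for the power laws $|x|^a/a-|x|^b/b$ with $-n<b\le 2-n\le a$, and in particular for Newtonian repulsion with an arbitrary attractive power. The proof rests on a symmetrization which preserves the Newtonian energy and lowers the energy of every subharmonic kernel.
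\end{abstract}

\maketitle

\section{Introduction}
The {\it interaction energy} describes a large population of particles which repel each other at short range and attract each other at long range. Given a radial kernel $W(x)=W(|x|)$ on $\R^n$, $n\ge2$, it is defined on probability measures by
\[
E_W(\mu)=\iint W(x-y)\,d\mu(x)\,d\mu(y)\,.
\]
The model kernels are the power laws
\begin{equation}\label{power}
W_{a,b}(x)=\frac{|x|^a}{a}-\frac{|x|^b}{b}\,,\qquad -n<b<a\,,
\end{equation}
where $|x|^0/0$ stands for $\log|x|$. For these kernels minimizers always exist \cite{CCP}. A basic question is whether they are unique and inherit the radial symmetry of the kernel; see \cite{CFT,Frank} for background. Symmetry may fail when the repulsion is mild \cite{LM}. The purpose of this paper is to show that it holds, together with uniqueness, when the repulsion is at least as strong as the Newtonian one, however fast the attraction grows.

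\subsection*{The symmetry results} For a radial kernel we write $\Delta W=W''+(n-1)W'/r$, $r>0$. We say that $W\in C^2(0,\infty)$ is {\it admissible} if it is bounded from below, locally integrable in $\R^n$, and
\[
W(0):=\lim_{r\to0}W(r)=+\infty\,,\qquad\qquad \Delta W>0\quad\text{in }\R^n\setminus\{0\}\,.
\]
Minimizers are always understood among all Borel probability measures on $\R^n$.

\begin{theorem}\label{thm: main}
If $n\ge2$ and $W$ is admissible, then $E_W$ has at most one minimizer up to translations. Every minimizer is radially symmetric about its barycenter, and its support is a closed ball.
\end{theorem}

Since $\Delta W_{a,b}=(a+n-2)r^{a-2}-(b+n-2)r^{b-2}$, the kernel~\eqref{power} is admissible when $b\le2-n\le a$. Together with the existence theorem of \cite{CCP}, this gives our second result.

\begin{theorem}\label{thm: power}
Let $n\ge2$, $-n<b\le 2-n\le a$ and $b<a$. Then the energy of $W_{a,b}$ has exactly one minimizer up to translations. It is radially symmetric, and its support is a closed ball.
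\end{theorem}

\begin{remark}[Earlier results]
For $2\le a\le4$ the energy is strictly convex along segments of measures with a common barycenter. Uniqueness and symmetry follow from this, as shown by Lopes \cite{Lopes}; see also \cite{CS1}, and \cite{FM} for explicit minimizers. Shu \cite{Shu} pushed the convexity method to values of $a$ slightly below $2$ and slightly above $4$. For Newtonian repulsion, $b=2-n$, Fetecau, Huang and Kolokolnikov \cite{FHK,FH} proved that there is a unique steady state {\it among those supported on a ball}, and observed numerically that it attracts the dynamics. To the best of our knowledge, symmetry and uniqueness of minimizers were open for $a$ away from the interval $[2,4]$, even for the Coulomb repulsion in $\R^3$. Our results concern global minimizers only, and they do not cover the ranges $b>2-n$ and $a<2-n$.
\end{remark}

Theorem~\ref{thm: main} comes from a rearrangement inequality. We denote the Newtonian kernel and its energy by
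\[
\Phi(r)=\frac{r^{2-n}}{n-2}\quad(n\ge3)\,,\qquad\Phi(r)=-\log r\quad(n=2)\,,\qquad\qquad I(\mu)=E_\Phi(\mu)\,,
\]
and we let $\P$ be the class of compactly supported probability measures with $I(\mu)<\infty$.

\begin{theorem}\label{thm: rearr}
For every $\mu\in\P$ there exists a radial measure $\mu\sh\in\P$ with $I(\mu\sh)=I(\mu)$ such that
\begin{equation}\label{rearr}
E_W(\mu\sh)\le E_W(\mu)
\end{equation}
for every $W\in C^2(0,\infty)$ with $\Delta W\ge0$. If $\Delta W>0$ and $E_W(\mu\sh)=E_W(\mu)<\infty$, then $\mu$ is a translate of $\mu\sh$.
\end{theorem}

\subsection*{Strategy of the proof} The usual symmetrizations do not apply. Schwarz rearrangement lowers the attraction but raises the repulsion. Averaging over rotations lowers the repulsion but may raise the attraction. We follow instead the route taken by Maggi, Ponsiglione and Pratelli \cite{MPP} for the isodiametric inequality. They write the perimeter of a convex body as an average over projections by the Cauchy formula, apply the isodiametric inequality to each projection, and use that all the projections of a ball are again extremal.

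We do the same for measures, with projections of codimension two. In this codimension the Newtonian energy becomes an $L^2$ norm, which is unchanged by Schwarz rearrangement, so the conflict between attraction and repulsion disappears. Moreover, every radially decreasing density in $\R^{n-2}$ is the projection of a radial measure in $\R^n$. In the plane there is no room for such projections, and we replace them with an argument on polynomial lemniscates. Theorem~\ref{thm: rearr} is proved in Section~\ref{section: rearr} and Theorem~\ref{thm: main} in Section~\ref{section: main}. Two examples are given in Section~\ref{section: examples}.

\begin{remark}[Sources of the ingredients]
Formula~\eqref{cauchy3} below belongs to the potential theoretic approach to Marstrand's projection theorem \cite[Chapter 9]{Mattila}. One-dimensional projections were used by Carrillo and Shu \cite{CS2} to study anisotropic energies with quadratic attraction. For $n\ge3$, Lemma~\ref{lemma: convex} is equivalent, after projection, to a convexity property discovered by Delgadino, Yan and Yao \cite{DYY} for aggregation-diffusion equations; we give a direct proof. Lemma~\ref{lemma: layers} is a discrete form of the decomposition of Buyarov and Rakhmanov \cite{BR}, based on the constrained equilibrium problem of \cite{Rakhmanov}. Lemma~\ref{lemma: lemniscate} is in the spirit of the moment inequalities of \cite{BLP}.
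\end{remark}

\subsection*{Connection between the interaction problem and the isodiametric problem} For $s>0$ we set
\[
\Phi_s(x)=\big(\Phi(s)-\Phi(|x|)\big)^+\,,\qquad\qquad A_s(\mu)=E_{\Phi_s}(\mu)\,.
\]
The function $\Phi_s$ is continuous and subharmonic in $\R^n$, and $A_s(\mu)=0$ exactly when $\spt\mu$ has diameter at most $s$. Thus $A_s$ is a penalization of the diameter constraint. We shall see in~\eqref{decomposition} that every subharmonic energy is a superposition of $I$ and the $A_s$.

Let $n\ge3$ and $k=n-2$, and let $\om_k$ be the volume of the unit ball of $\R^k$. Let $\G$ be the Grassmannian of $k$-planes in $\R^n$, with its invariant probability measure $dV$. For $V\in\G$ we denote by $\pi_V$ the orthogonal projection on $V\simeq\R^k$, and by $\mu_V$ the image of $\mu$ under $\pi_V$. For a probability measure $\nu$ on $\R^k$ we set
\[
N_s(\nu)=(\nu\otimes\nu)\big\{|y-y'|<s\big\}\,,
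\]
and we agree that $\|\nu\|_2=\infty$ unless $\nu$ has a density in $L^2$. The following identities take the place of the Cauchy formula.

\begin{theorem}\label{thm: cauchy}
If $n\ge3$, $\mu$ is a probability measure on $\R^n$, $s>0$ and $x_0\in\R^n$, then
\begin{align}
\int\Phi_s(x-x_0)\,d\mu(x)&=\Phi(s)\int_\G\mu_V\big\{|y-\pi_Vx_0|\ge s\big\}\,dV\,,\label{cauchy1}\\
A_s(\mu)&=\Phi(s)\int_\G\big(1-N_s(\mu_V)\big)\,dV\,,\label{cauchy2}\\
I(\mu)&=\frac{\om_k}{k}\int_\G\|\mu_V\|_2^2\,dV\,.\label{cauchy3}
\end{align}
\end{theorem}

\begin{remark}[The isodiametric principle for capacity]
Let $\mu\in\P$ be supported in a set of diameter $2$. By~\eqref{prop2} below, $A_2(\mu\sh)=0$. Hence $\mu\sh$ is supported in the closed unit ball, and $I(\mu)=I(\mu\sh)\ge\Phi(1)$. We recover the classical fact that balls maximize the Newtonian capacity among sets of given diameter \cite{PS}. Problems of this kind arise from~\eqref{power} as $a\to\infty$, see \cite{BCH}. For recent work on them we refer to \cite{CL1,CL2}.
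\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm: cauchy}]
Let $\s_\rho$ be the uniform probability measure on the sphere $\pa B_\rho\subset\R^n$. Its projection on a $k$-plane has density proportional to $(\rho^2-|y|^2)^{(n-k-2)/2}$ on $\{|y|<\rho\}$. Since $k=n-2$, we have Archimedes' principle:
\begin{equation}\label{archimedes}
(\s_\rho)_V\ \text{ is the uniform probability measure on the ball of radius $\rho$ in $V$}\,.
\end{equation}
By rotation invariance, the set of those $V$ with $|\pi_Vx|<s$ has measure $\min\{1,(s/|x|)^k\}$. Multiplying by $\Phi(s)$, we find
\[
\Phi_s(x)=\Phi(s)\int_\G1_{\{|\pi_Vx|\ge s\}}\,dV\,,
\]
and~\eqref{cauchy1} and~\eqref{cauchy2} follow by integration. As $\Phi(s)-\Phi_s=\min\{\Phi,\Phi(s)\}$, we can rewrite~\eqref{cauchy2} as
\begin{equation}\label{truncated}
\iint\min\{\Phi(x-y),\Phi(s)\}\,d\mu\,d\mu=\frac{\om_k}k\int_\G\frac{N_s(\mu_V)}{\om_ks^k}\,dV\,.
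\end{equation}
Let $\chi_s$ be the uniform probability density on the ball of radius $s$ in $\R^k$. If $\nu\in L^2$, then $N_s(\nu)/(\om_ks^k)=\langle\nu,\nu*\chi_s\rangle$ is at most $\|\nu\|_2^2$, and it converges to $\|\nu\|_2^2$ as $s\to0$. If $\nu\notin L^2$, this quotient tends to infinity, because it is at least $2^{-k}\|\nu*\chi_{s/2}\|_2^2$. We now let $s\to0$ in~\eqref{truncated}. The left-hand side increases to $I(\mu)$. The upper bound just noticed gives one inequality in~\eqref{cauchy3}, and Fatou's lemma gives the other.
\end{proof}

\section{Proof of the rearrangement inequality}\label{section: rearr}

We start by decomposing a subharmonic kernel. Let $W\in C^2(0,\infty)$ and
\[
w(s)=s^{n-1}\Delta W(s)=\big(s^{n-1}W'(s)\big)'\ge0\,.
\]
Set $K_s=\Phi_s$ for $s\ge1$, and $K_s=\Phi_s+\Phi-\Phi(s)=(\Phi-\Phi(s))^+$ for $s<1$. Then
\begin{equation}\label{taylor}
W(r)=\alpha+\beta\,\Phi(r)+\int_0^\infty K_s(r)\,w(s)\,ds\,,\qquad r>0\,,
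\end{equation}
with $\beta=-W'(1)$ and $\alpha=W(1)-\beta\Phi(1)$. Indeed, since $\Phi'(r)=-r^{1-n}$, the two sides have the same Laplacian, and the same value and derivative at $r=1$. A measure $\mu\in\P$ has no atoms, so $E_W(\mu)\in(-\infty,\infty]$ is well defined and
\begin{equation}\label{decomposition}
E_W(\mu)=\alpha+\beta I(\mu)+\int_0^1\big(A_s(\mu)+I(\mu)-\Phi(s)\big)w(s)\,ds+\int_1^\infty A_s(\mu)\,w(s)\,ds\,,
\end{equation}
where both integrands are non-negative. A direct computation also gives $|x|^2=2n\int_0^\infty\Phi_s(x)s^{n-1}ds$. Hence, if $\mu$ has barycenter at the origin,
\begin{equation}\label{variance}
\int|x|^2\,d\mu=2n\int_0^\infty\Big(\int\Phi_s\,d\mu\Big)s^{n-1}\,ds=n\int_0^\infty A_s(\mu)\,s^{n-1}\,ds\,.
\end{equation}
Theorem~\ref{thm: rearr} will be deduced from the following statement.

\begin{proposition}\label{prop: main}
For every $\mu\in\P$ there exists a radial measure $\mu\sh\in\P$ such that, for all $s>0$ and $x_0\in\R^n$,
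\begin{align}
I(\mu\sh)&\le I(\mu)\,,\label{prop1}\\
A_s(\mu\sh)&\le A_s(\mu)\,,\label{prop2}\\
\int\Phi_s\,d\mu\sh&\le\int\Phi_s(x-x_0)\,d\mu(x)\,.\label{prop3}
\end{align}
\end{proposition}

\subsection{Radial measures} A compactly supported radial probability measure with no atom at the origin can be written as $\int_0^1\s_{\rho(m)}\,dm$, where $\rho:(0,1)\to(0,\infty)$ is bounded and non-decreasing. We call the non-increasing function $h=\Phi\circ\rho$ its {\it profile}, and we denote the measure by $\mu[h]$. By Newton's theorem, the mutual Newtonian energy of $\s_\rho$ and $\s_{\rho'}$ is $\Phi(\max\{\rho,\rho'\})$. Therefore
\begin{equation}\label{radial}
I(\mu[h])=2\int_0^1m\,h(m)\,dm\,,\qquad\qquad\int\Phi_s\,d\mu[h]=\int_0^1\big(\Phi(s)-h(m)\big)^+dm\,.
\end{equation}
The first expression is linear in $h$ and the second is convex. Moreover,
\begin{equation}\label{radialA}
A_s(\mu[h])=\int_0^1\!\!\int_0^1G_s\big(h(m),h(m')\big)\,dm\,dm'\,,
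\end{equation}
where $G_s(\Phi(\rho),\Phi(\rho'))=\iint\Phi_s(x-y)\,d\s_\rho(x)\,d\s_{\rho'}(y)$.

\begin{lemma}\label{lemma: convex}
For every $n\ge2$ and $s>0$, the function $G_s$ is jointly convex in its two variables.
\end{lemma}

\begin{proof}
By mollification, we may replace $\Phi_s$ with a smooth radial subharmonic function $\vphi$. Let $\langle\cdot\rangle$ denote the average over $\theta,\theta'\in\pa B_1$, and let
\[
G(h,h')=\big\langle\vphi(\rho\theta-\rho'\theta')\big\rangle\,,\qquad h=\Phi(\rho)\,,\quad h'=\Phi(\rho')\,.
\]
Since $\pa_h=-\rho^{n-1}\pa_\rho$, the divergence theorem gives
\[
\pa_hG=-\frac1{|\pa B_1|}\Big\langle\int_{B_\rho}\Delta\vphi(x-\rho'\theta')\,dx\Big\rangle\,.
\]
We differentiate again, using the divergence theorem once more for the mixed derivative. Writing $\Delta\vphi$ for $\Delta\vphi(\rho\theta-\rho'\theta')$, we get
\[
\pa_h^2G=\rho^{2n-2}\langle\Delta\vphi\rangle\,,\qquad\pa_{h'}^2G=(\rho')^{2n-2}\langle\Delta\vphi\rangle\,,\qquad\pa_h\pa_{h'}G=-(\rho\rho')^{n-1}\langle\theta\cdot\theta'\,\Delta\vphi\rangle\,.
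\]
So the Hessian form of $G$ at the vector $(\xi,\xi')$ equals $\big\langle|\xi\rho^{n-1}\theta-\xi'(\rho')^{n-1}\theta'|^2\,\Delta\vphi\big\rangle\ge0$.
\end{proof}

\subsection{The case $n\ge3$} We apply to each projection the following case of the Riesz rearrangement inequality. For characteristic functions it contains the isodiametric inequality.

\begin{theorem*}[{\cite[Theorems 3.4 and 3.7]{LL}}]
Let $f$ be a probability density on $\R^k$ and let $f^*$ be its symmetric decreasing rearrangement. Then $\|f^*\|_2=\|f\|_2$ and, for all $s>0$ and $y_0\in\R^k$,
\begin{equation}\label{riesz}
N_s(f)\le N_s(f^*)\,,\qquad\qquad\int_{\{|y-y_0|<s\}}f\le\int_{\{|y|<s\}}f^*\,.
\end{equation}
\end{theorem*}

\begin{proof}[Proof of Proposition~\ref{prop: main} for $n\ge3$]
Let $\spt\mu\subset B_R$. By~\eqref{cauchy3}, for a.e.\ $V$ the measure $\mu_V$ has a density $f_V\in L^2$. By the layer cake formula, $f_V^*$ is a mixture of uniform densities on centered balls. That is,
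\[
f_V^*=\int_0^1\chi_{\rho_V(m)}\,dm\,,\qquad\text{with }\rho_V:(0,1)\to(0,R]\text{ non-decreasing.}
\]
The function $\rho_V$ depends measurably on $V$, since it is determined by the numbers $\int(f_V-t)^+$, $t>0$, which are lower semicontinuous in $V$. Let $h_V=\Phi\circ\rho_V$. By~\eqref{archimedes}, {\it every} projection of the radial measure $\mu[h_V]$ on a $k$-plane has density $f_V^*$. We apply Theorem~\ref{thm: cauchy} to $\mu[h_V]$, and then~\eqref{riesz}, to obtain
\begin{align*}
I(\mu[h_V])&=\frac{\om_k}k\,\|f_V\|_2^2\,,\\
A_s(\mu[h_V])&=\Phi(s)\big(1-N_s(f_V^*)\big)\le\Phi(s)\big(1-N_s(\mu_V)\big)\,,\\
\int\Phi_s\,d\mu[h_V]&=\Phi(s)\int_{\{|y|\ge s\}}f_V^*\le\Phi(s)\,\mu_V\big\{|y-\pi_Vx_0|\ge s\big\}\,.
\end{align*}
Integrating over $\G$ and applying Theorem~\ref{thm: cauchy} to $\mu$, we see that \eqref{prop1}--\eqref{prop3} hold for the measures $\mu[h_V]$ on average over $V$. We set
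\[
h\sh(m)=\int_\G h_V(m)\,dV\,,\qquad\qquad\mu\sh=\mu[h\sh]\,.
\]
The function $h\sh$ is non-increasing, $h\sh\ge\Phi(R)$, and $2\int_0^1m\,h\sh\,dm=I(\mu)$ by~\eqref{radial}. Hence $h\sh$ is finite on $(0,1)$, $\mu\sh\in\P$, and~\eqref{prop1} holds. Finally, \eqref{prop2} and~\eqref{prop3} follow from Jensen's inequality, thanks to~\eqref{radial}, \eqref{radialA} and Lemma~\ref{lemma: convex}.
\end{proof}

\subsection{The case $n=2$} We identify $\R^2$ with $\C$. Now $\Phi_s(z)=\log^+(|z|/s)$, and we write
\[
p_\lambda(z)=\int\log|z-z'|\,d\lambda(z')\,.
\]
The plan is to split $\mu$ into thin layers and to replace each layer with a circle. The first lemma shows that this lowers $A_s$.

\begin{lemma}\label{lemma: lemniscate}
Let $\lambda,\lambda'$ be compactly supported probability measures on $\C$, and let $c,c'>0$ be such that $p_\lambda\ge\log c$ and $p_{\lambda'}\ge\log c'$ everywhere. Then, for every $s>0$,
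\begin{equation}\label{pair}
\iint\Phi_s(z-z')\,d\lambda(z)\,d\lambda'(z')\ge\iint\Phi_s(z-z')\,d\s_c(z)\,d\s_{c'}(z')\,.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step I: lemniscates.} Let $P$ and $Q$ be monic polynomials of degree $N$, and fix $\tau\in\C$ with $|\tau|=1$ and $\tau^N\ne1$. For $\zeta\ne0$, let $z_i(\zeta)$ and $z'_l(\zeta)$, $1\le i,l\le N$, be the roots of
\[
P(z)=(c\,\zeta)^N\,,\qquad\qquad Q(z')=(c'\tau\zeta)^N\,.
\]
For $0\le j\le N^2$, let $M_j(\zeta)$ be the sum of the $j$ largest among the numbers $\log|z_i(\zeta)-z'_l(\zeta)|$. As $\zeta\to\infty$, up to relabelling, $z_i/\zeta\to c\,\eta^i$ and $z'_l/\zeta\to c'\tau\eta^l$, where $\eta=e^{2\pi\sqrt{-1}/N}$. Therefore
\[
M_j(\zeta)-j\log|\zeta|\to M_j^0\,,
\]
where $M_j^0$ is the sum of the $j$ largest among the finite numbers $\log|c\,\eta^i-c'\tau\eta^l|$.

Outside a finite set of values of $\zeta$ the roots are locally holomorphic. There $M_j$ is locally a maximum of finitely many sums of logarithms of moduli of holomorphic functions. Since $M_j$ is continuous with values in $[-\infty,\infty)$, the finite set is removable, and $M_j-j\log|\zeta|$ is subharmonic in $\C\setminus\{0\}$. Its mean over $\{|\zeta|=r\}$ is convex in $\log r$ and tends to $M_j^0$ as $r\to\infty$, so it is non-increasing. Hence $\int M_j\,d\s_1\ge M_j^0$. Since $\sum_{i,l}\Phi_s(z_i-z'_l)=\max_j(M_j-j\log s)$, we deduce
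\[
\int\sum_{i,l}\Phi_s\big(z_i(\zeta)-z'_l(\zeta)\big)\,d\s_1(\zeta)\ge\max_j\big(M_j^0-j\log s\big)=\sum_{i,l}\Phi_s\big(c\,\eta^i-c'\tau\eta^l\big)\,.
\]
We divide by $N^2$ and average over $\tau$, noticing that $(\zeta,\tau\zeta)$ is then uniformly distributed on the torus. This proves~\eqref{pair} for the measures $\lambda_P$ and $\lambda'_Q$, where $\lambda_P$ is the average over $|\zeta|=1$ of the normalized counting measure of the roots of $P(z)=(c\,\zeta)^N$, and $\lambda'_Q$ is defined likewise with $Q$ and $c'$.

\smallskip\noindent
{\bf Step II: approximation.} Choose $P=P_N$ with zeros in a fixed disc and with normalized zero counting measures converging weakly to $\lambda$. Then $N^{-1}\log|P_N|\to p_\lambda$ in $L^1_{\rm loc}$. Consequently
\[
p_{\lambda_{P_N}}=\frac1N\int\log\big|P_N-(c\,\zeta)^N\big|\,d\s_1(\zeta)=\max\Big\{\frac1N\log|P_N|,\log c\Big\}\to\max\{p_\lambda,\log c\}=p_\lambda
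\]
in $L^1_{\rm loc}$. The measures $\lambda_{P_N}$ are supported within distance $c$ of that disc, and taking Laplacians we see that they converge weakly to $\lambda$. We treat $\lambda'$ in the same way. As $\Phi_s$ is continuous, \eqref{pair} passes to the limit.
\end{proof}

The second lemma provides layers for which the replacement almost preserves the Newtonian energy.

\begin{lemma}\label{lemma: layers}
Let $f$ be a bounded probability density on $\C$ whose support has diameter $D<\infty$, and let $J\ge1$ be an integer. There are probability densities $f_1,\dots,f_J$ with $f=J^{-1}\sum_jf_j$ such that the numbers $c_j$ defined by $\log c_j=\min p_{f_j}$ satisfy $0<c_j\le D$ and
\begin{equation}\label{layers}
I\Big(\frac1J\sum_{j=1}^J\s_{c_j}\Big)\le I(f)+\frac{\log\big(\pi e\,D^2J\|f\|_\infty\big)}{2J}\,.
\end{equation}
\end{lemma}

\begin{proof}
We define $f_J,f_{J-1},\dots,f_1$ in this order. The remainder $g_j=Jf-\sum_{i>j}f_i$ is non-negative and has integral $j$. Let $f_j$ minimize $I$ among the probability densities $\vphi$ with $0\le\vphi\le g_j$. A minimizer exists, since this class is weakly compact in $L^2$ and the logarithmic kernel is square integrable on bounded sets. Clearly $f_1=g_1$, so that $\sum_jf_j=Jf$. The potentials $p_j=p_{f_j}$ are continuous.

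Let $j\ge2$. Moving a small mass from $\{f_j>0\}$ to $\{f_j<g_j\}$, we find a constant $\gamma$ such that $p_j\ge\gamma$ a.e.\ on $\{f_j>0\}$ and $p_j\le\gamma$ a.e.\ on $\{f_j<g_j\}$. Since $p_j$ is harmonic outside $\spt f_j$ and tends to $+\infty$ at infinity, the minimum principle gives $p_j\ge\gamma$ everywhere. Hence $p_j=\gamma=\log c_j$ a.e.\ on $\{f_j<g_j\}=\{g_{j-1}>0\}$, and so
\begin{equation}\label{offdiag}
\int p_j\,f_i=\int p_i\,f_j=\log c_j\le\log\max\{c_i,c_j\}\qquad\text{for }i<j\,.
\end{equation}

For every $j$ we have $p_j\le\log D$ on $\spt f$, and thus $c_j\le D$. Also $f_j\le M:=J\|f\|_\infty$, so $p_j(z)$ is at least the mean of $\log|\cdot|$ over the centered disc of area $1/M$. This mean equals $-\frac12\log(\pi eM)$. It follows that
\begin{equation}\label{diag}
\int p_j\,f_j\le\log D\le\log c_j+\frac12\log(\pi eD^2M)\,.
\end{equation}
Now $-I(f)=J^{-2}\sum_{i,j}\int p_jf_i$, while $-I(J^{-1}\sum_j\s_{c_j})=J^{-2}\sum_{i,j}\log\max\{c_i,c_j\}$. Thus~\eqref{layers} follows from~\eqref{offdiag} and~\eqref{diag}.
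\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: main} for $n=2$]
Let $f^\e$ be the convolution of $\mu$ with a radial mollifier supported in $B_\e$. Since $\Phi$ is superharmonic, $I(f^\e)\le I(\mu)$. We apply Lemma~\ref{lemma: layers} to $f^\e$, with $J$ so large that the error in~\eqref{layers} is at most $\e$, and we set $\nu^\e=J^{-1}\sum_j\s_{c_j}$. Then $I(\nu^\e)\le I(\mu)+\e$. Applying Lemma~\ref{lemma: lemniscate} to every pair $f_i,f_j$, we get $A_s(\nu^\e)\le A_s(f^\e)$. Moreover, by Jensen's inequality,
\[
\int\Phi_s(z-x_0)f_j(z)\,dz\ge\big(p_{f_j}(x_0)-\log s\big)^+\ge\Phi_s(c_j)\,,
\]
so that $\int\Phi_s\,d\nu^\e\le\int\Phi_s(z-x_0)f^\e(z)\,dz$. The radial measures $\nu^\e$ are supported in a fixed disc. Let $\mu\sh$ be a weak limit of them along a sequence $\e\to0$. Then \eqref{prop1}--\eqref{prop3} follow from the lower semicontinuity of $I$ and the continuity of $\Phi_s$.
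\end{proof}

\subsection{Conclusion} We shall use the classical fact that $I(\mu-\nu)>0$ for any two distinct measures $\mu,\nu\in\P$, see \cite[Chapter I]{Landkof}.

\begin{proof}[Proof of Theorem~\ref{thm: rearr}]
Let $\mu\sh$ be given by Proposition~\ref{prop: main}. By~\eqref{prop2}, the energy of the kernel $\min\{\Phi,\Phi(s)\}=\Phi(s)-\Phi_s$ at $\mu\sh$ is at least its energy at $\mu$. Letting $s\to0$ we find $I(\mu\sh)\ge I(\mu)$, and so $I(\mu\sh)=I(\mu)$ by~\eqref{prop1}. Now~\eqref{rearr} follows from~\eqref{decomposition} and~\eqref{prop2}. More precisely, if $E_W(\mu)<\infty$, then
\begin{equation}\label{deficit}
E_W(\mu)-E_W(\mu\sh)=\int_0^\infty\big(A_s(\mu)-A_s(\mu\sh)\big)\,w(s)\,ds\,.
\end{equation}

Assume that $w>0$ and that~\eqref{deficit} vanishes. Then $A_s(\mu)=A_s(\mu\sh)$ for a.e.\ $s$. Translate $\mu$ so that its barycenter is the origin. By~\eqref{variance}, the measures $\mu$ and $\mu\sh$ have the same second moment. By~\eqref{variance} again, and by~\eqref{prop3}, we get $\int\Phi_s\,d\mu=\int\Phi_s\,d\mu\sh$ for a.e.\ $s$, and hence for every $s$ by continuity. Since
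\[
\int\Phi_s\,d\mu=\int_s^\infty t^{1-n}\,\mu\{|x|>t\}\,dt\,,
\]
the function $|x|$ has the same distribution under $\mu$ and under $\mu\sh$. The potential $\Phi*\mu\sh$ is radial, so $\int\Phi*\mu\sh\,d\mu=I(\mu\sh)$. Therefore $I(\mu-\mu\sh)=I(\mu)-I(\mu\sh)=0$, that is, $\mu=\mu\sh$.
\end{proof}

\section{Proof of the symmetry results}\label{section: main}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Adding a constant, we assume $W\ge0$. Since $\Delta W>0$, we have $W=\psi\circ\Phi$ with $\psi$ strictly convex. In particular the limit $W(\infty)\in[0,\infty]$ exists. Let $\mu$ be a minimizer, and set $C=E_W(\mu)$ and $U=W*\mu$. We have $C<\infty$ because $W$ is locally integrable, and so $\mu$ has no atoms. Comparing $\mu$ with $(1+\e\vphi)\mu$, where $\vphi$ is bounded and $\int\vphi\,d\mu=0$, we find that $U=C$ $\mu$-a.e. As $U$ is lower semicontinuous,
\begin{equation}\label{EL}
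U\le C\qquad\text{on }\spt\mu\,.
\end{equation}

\smallskip\noindent
{\bf Step I: $\mu$ belongs to $\P$.} We claim that $C<W(\infty)$. We may assume $W(\infty)<\infty$. With $\kappa=2^{2-n}$ we then have
\[
W(2r)<\kappa\,W(r)+(1-\kappa)\,W(\infty)\,,\qquad r>0\,.
\]
For $n\ge3$ this is the strict convexity of $\psi$, since $\Phi(2r)=\kappa\,\Phi(r)$. For $n=2$ it holds because a strictly convex function on $\R$ with a finite limit at $-\infty$ is strictly increasing. Comparing $\mu$ with its dilation by a factor $2$, we get $C<\kappa C+(1-\kappa)W(\infty)$. This is impossible if $n=2$, and it proves the claim if $n\ge3$.

By Fatou's lemma, $\liminf_{|x|\to\infty}U(x)\ge W(\infty)>C$. Hence $\spt\mu$ is compact by~\eqref{EL}. Finally, $\psi$ is convex and tends to $+\infty$ at $+\infty$, so $\Phi$ is bounded above by a multiple of $1+W$. Thus $I(\mu)<\infty$.

\smallskip\noindent
{\bf Step II: symmetry.} By Theorem~\ref{thm: rearr} and minimality, $E_W(\mu\sh)=E_W(\mu)$. By the equality case of that theorem, $\mu$ is a translate of the radial measure $\mu\sh$.

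\smallskip\noindent
{\bf Step III: uniqueness.} Let $\mu[h_0]$ and $\mu[h_1]$ be two radial minimizers, and let $h=(h_0+h_1)/2$. By~\eqref{radial}, $I(\mu[h])$ is the mean of $I(\mu[h_0])$ and $I(\mu[h_1])$. By~\eqref{radialA} and Lemma~\ref{lemma: convex},
\[
d(s):=\frac{A_s(\mu[h_0])+A_s(\mu[h_1])}2-A_s(\mu[h])\ge0\,.
\]
Hence~\eqref{decomposition} gives $E_W(\mu[h])=C-\int_0^\infty d(s)\,w(s)\,ds$, which forces $d=0$ a.e. By~\eqref{variance}, the second moment of $\mu[h]$ is then the mean of those of $\mu[h_0]$ and $\mu[h_1]$. But the second moment of $\mu[h]$ is $\int_0^1\Phi^{-1}(h(m))^2\,dm$, and the function $(\Phi^{-1})^2$ is strictly convex. We conclude that $h_0=h_1$ a.e.

\smallskip\noindent
{\bf Step IV: the support is a ball.} Let $\mu=\mu[h]$ be the radial minimizer. If its support is not a ball, then $\R^n\setminus\spt\mu$ has a bounded component $\Omega$. Since $\mu$ has no atom at the origin, $\Omega$ is either a centered ball or a centered annulus with positive inner radius. In $\Omega$ the function $U$ is of class $C^2$, and $\Delta U=\Delta W*\mu>0$. Comparing $\mu$ with $(1-\e)\mu+\e\nu$, where $\nu$ is uniform on a small ball in $\Omega$, we find $U\ge C$ in $\Omega$.

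On the other hand, by~\eqref{taylor},
\[
U=\alpha+\beta\,\Phi*\mu+\int_0^\infty(K_s*\mu)\,w(s)\,ds\,.
\]
The radial function $\Phi*\mu=\int_0^1\min\{\Phi,h(m)\}\,dm$ is continuous on $\overline\Omega$ and harmonic in $\Omega$. Hence each radial function $K_s*\mu$ is continuous on $\overline\Omega$ and subharmonic in $\Omega$, so it lies below the harmonic function with the same boundary values. Integrating in $s$ and using~\eqref{EL} on $\pa\Omega$, we get $U\le C$ in $\Omega$. Thus $U$ is constant in $\Omega$, which contradicts $\Delta U>0$.
\end{proof}

\section{Examples}\label{section: examples}

We first show how Theorem~\ref{thm: cauchy} can be used to compute a minimizer outside the range $2\le a\le4$.

\begin{example}[Coulomb repulsion and linear attraction in $\R^3$]
Let $n=3$ and $W=W_{1,-1}=|x|+|x|^{-1}$, and let $\mu$ have finite energy. For a line $V$, let $m_V$ be the distribution function of $\mu_V$. It is absolutely continuous for a.e.\ $V$. We have $|x|=2\int_\G|\pi_Vx|\,dV$ and $\iint|y-y'|\,d\mu_V\,d\mu_V=2\int m_V(1-m_V)\,dy$. Hence, by~\eqref{cauchy3},
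\[
E_W(\mu)=\int_\G\int_\R\Big(2\,(m_V')^2+4\,m_V(1-m_V)\Big)dy\,dV\ge4\sqrt2\int_0^1\sqrt{m(1-m)}\,dm=\frac\pi{\sqrt2}\,.
\]
Let $R=\pi/\sqrt8$. Equality holds if $m_V(y)=(1+\sin\sqrt2\,y)/2$ for $|y|<R$ and for every $V$. This is the case for the probability density
\[
\frac{\sin(\sqrt2\,|x|)}{2\pi|x|}\,1_{B_R}(x)\,,
\]
which by Theorem~\ref{thm: power} is the only minimizer up to translations.
\end{example}

The last example shows that a Newtonian singularity and a confining attraction do not force symmetry on their own. For the failure of symmetry with less singular repulsion, see \cite{BCH,LM}.

\begin{example}[Subharmonicity cannot be dropped]
Let $n\ge3$ and $\delta=1/10$. Let $W_0\ge0$ be a smooth function which tends to $+\infty$ at infinity and vanishes exactly on $[0,2\delta]\cup[1-2\delta,1+2\delta]$. We claim that the energy of $\Phi+tW_0$ has no radial minimizer for $t$ large.

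Let $\nu$ be the mean of $\s_\delta$ and of its translate by a unit vector. Then $E_{W_0}(\nu)=0$ and, by Newton's theorem, $I(\nu)=(\Phi(\delta)+\Phi(1))/2<\Phi(\delta)$. Suppose that there are radial minimizers $\mu_t$ along a sequence $t\to\infty$. They satisfy
\[
I(\mu_t)+t\,E_{W_0}(\mu_t)\le I(\nu)\,.
\]
By symmetry, $\mu_t\{y:x\cdot y\le0\}\ge1/2$ for every $x$. Hence $2E_{W_0}(\mu_t)\ge\mu_t\{|x|\ge R\}\inf_{r\ge R}W_0(r)$ for every $R$, and the sequence is tight. Any weak limit $\mu$ is radial, with $E_{W_0}(\mu)=0$ and $I(\mu)\le I(\nu)$. If $\pa B_\rho\subset\spt\mu$, then every distance in $[0,2\rho]$ occurs in $\spt\mu$, and so $\rho\le\delta$. Therefore $I(\mu)\ge\Phi(\delta)>I(\nu)$, a contradiction.
\end{example}

\end{document}
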